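\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Mut}{Mut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coker}{coker}
\newcommand{\CC}{\mathcal C}
\newcommand{\TT}{\mathcal T}
\newcommand{\Tb}{\overline{\mathcal T}}
\newcommand{\Fb}{\overline{\mathcal F}}
\newcommand{\NN}{\mathsf N}
\newcommand{\PP}{\mathsf P}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Reddening sequences and Jacobian algebras]{Reddening sequences for quivers with finite dimensional Jacobian algebra}
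\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quiver with a maximal green sequence, or more generally a reddening sequence, has a finite dimensional Jacobian algebra for every nondegenerate potential. The converse fails for once-punctured closed surfaces and for $\mathbb X_7$, where all cluster variables have positive degree for some grading. We prove that, for arbitrary quivers, such a grading on a subquiver in the mutation class is the only obstruction to the converse. We also show that in any $2$-Calabi--Yau category whose cluster-tilting object has a singular exchange matrix, the complex of rigid objects has at most two components, and we determine when it has two. As a consequence, the reachability problem for rigid objects reduces to invertible exchange matrices, and is settled for exchange matrices of rank two and any size.
\end{abstract}

\maketitle

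\section{Introduction}

Much of the theory of the cluster algebras of Fomin and Zelevinsky \cite{FZ} depends on one combinatorial hypothesis on the underlying quiver $Q$. Keller formulated it as the existence of a maximal green sequence. Muller \cite{Mu} showed that this property can be lost under mutation, while the weaker property of having a \emph{reddening sequence} cannot. The weaker property is the one that the applications use. It computes the refined Donaldson--Thomas invariant of $Q$, and for coefficients of full rank it gives the theta basis \cite{GHKK} and the generic basis \cite{Qin} of the upper cluster algebra. See \cite{Ke} for a survey.

Such sequences have been constructed family by family; see for instance \cite{GS,Ya}. For finite mutation type the answer is complete. Mills \cite{Mi} proved that every such quiver has a maximal green sequence, apart from the quivers of once-punctured closed surfaces and the two quivers of type $\mathbb X_7$.

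For general quivers there is a necessary condition from representation theory. If $Q$ has a reddening sequence and $W$ is a nondegenerate potential, then the Jacobian algebra of $(Q,W)$ is finite dimensional \cite{BDP,Ke}. (See \cite{CT} for recent obstructions to finite dimensionality.) This condition is not sufficient, since the exceptions in the theorem of Mills satisfy it for suitable potentials \cite{La1,La3}. These exceptions share a feature, which Ladkani \cite{La2} and Seven \cite{Se} used to rule out maximal green sequences. We call a quiver with at least two vertices \emph{positively graded} if, for every quiver in its mutation class, the kernel of the exchange matrix is spanned by a vector with strictly positive entries. Our first result is that nothing else can go wrong.

\begin{theorem}\label{thm:main}
Let $Q$ be a quiver and let $W$ be a nondegenerate potential on $Q$. Then $Q$ has a reddening sequence if and only if
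\begin{enumerate}
\item[(A)] the Jacobian algebra of $(Q,W)$ is finite dimensional, and
\item[(B)] no quiver mutation equivalent to $Q$ has a positively graded induced subquiver.
\end{enumerate}
\end{theorem}

A positively graded quiver has corank one, and so an odd number of vertices. In particular, if (A) holds and $Q$ has corank different from one, then $Q$ has a reddening sequence as soon as all smaller subquivers in its mutation class do.

Once-punctured closed surfaces are also exceptional in a second way. Fomin, Shapiro and Thurston \cite{FST} showed that the tagged arc complex of such a surface has two components, and that the tagged triangulations of any other surface are connected by flips. Our second result extends this dichotomy beyond surfaces. Let $\CC$ be a Hom-finite $2$-Calabi--Yau triangulated category with a cluster-tilting object, whose quiver may have loops and $2$-cycles. Let $\Delta(\CC)$ be the simplicial complex whose faces are the basic rigid objects of $\CC$. A vector in the kernel of the exchange matrix assigns a degree to each object, by pairing with its index.

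\begin{theorem}\label{thm:conn}
Suppose that the exchange matrix has corank $r\geq1$, as it does whenever its size is odd. Then $\Delta(\CC)$ is connected, unless $r=1$ and no nonzero rigid object has degree zero. In that case $\Delta(\CC)$ has exactly two components, and the shift functor exchanges them.
\end{theorem}

The \emph{reachability problem} asks whether, for a quiver with a reddening sequence, every rigid object of the cluster category is obtained by mutations and so corresponds to a cluster monomial. The answer is known to be yes for acyclic quivers \cite{BMRRT}, for hereditary categories \cite{FG} and for surfaces \cite{QZ,Yu}. It has long been expected for the categories of Lie theory \cite{BIRS}, and the acyclic case of its monoidal analogue is treated in \cite{Sa}. Without a reddening sequence the answer can be no \cite{Pl2}.

\begin{theorem}\label{thm:reach}
Let $Q$ be a quiver with a reddening sequence and let $W$ be a nondegenerate potential. If the cluster category of $(Q,W)$ has an unreachable rigid object, then mutations and deletions of vertices turn $(Q,W)$ into a quiver with potential whose exchange matrix is invertible and whose complex of rigid objects is disconnected. In particular, every rigid object is reachable if the exchange matrix of $Q$ has rank at most two.
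\end{theorem}

Here rank means the rank of the matrix, and the number of vertices is arbitrary. Matrices of rank two are those that arise from log Calabi--Yau surfaces, and the last statement is a categorical counterpart of the theorem of Hacking and Keating \cite{HK} that the toric models of such a surface are related by elementary transformations. We do not settle the reachability problem for invertible exchange matrices. We also note that Theorem \ref{thm:main} concerns reddening sequences, and by Muller's example it does not hold for maximal green sequences.

All three theorems rest on one construction of rigid objects. To an object $X$ we attach a symmetric zero-sum game, played on the polytope of dimension vectors of the quotients of the corresponding module. If $X$ contains the shifted cluster-tilting object, then every equilibrium of this game determines a rigid object (Theorem \ref{thm:rigid}). Moving $X$ along a segment produces a path in $\Delta(\CC)$. The polytopes and their torsion pairs come from Baumann, Kamnitzer and Tingley \cite{BKT}, and their relation with general presentations is due to Fei \cite{Fei} and to Asai and Iyama \cite{AI}. Our way of combining them with the skew form was suggested by Cao's tropical invariant \cite{Cao} and by Kempf's optimal destabilizing subgroups \cite{Kem}.

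Sections \ref{sec:quivers} and \ref{sec:pres} contain background on quivers and on presentations. Section \ref{sec:eq} introduces equilibria and proves that they are rigid. Theorem \ref{thm:conn} is proved in Section \ref{sec:conn}. In Section \ref{sec:mut} we follow equilibria through mutation and restriction, and we prove Theorems \ref{thm:main} and \ref{thm:reach} in Sections \ref{sec:red} and \ref{sec:reach}.

\section{Quivers and reddening sequences}\label{sec:quivers}

A \textbf{quiver} $Q$ is a finite directed graph without loops or $2$-cycles. The $(i,j)$ entry of its \textbf{exchange matrix} is the number of arrows $i\to j$ minus the number of arrows $j\to i$. We write $\Mut(Q)$ for the mutation class of $Q$.

\begin{definition}
Add to $Q$ a frozen vertex $i'$ and an arrow $i\to i'$ for each vertex $i$. After a sequence of mutations at vertices of $Q$, a vertex of $Q$ is \textbf{red} if no arrow goes from it to a frozen vertex. The sequence is \textbf{reddening} if at its end all vertices of $Q$ are red. It is \textbf{maximal green} if, in addition, it never mutates at a red vertex.
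\end{definition}

\begin{theorem}[\cite{Mu}]\label{thm:muller}
If $Q$ has a reddening sequence, then so does every induced subquiver of every quiver in $\Mut(Q)$.
\end{theorem}

We work over $\mathbb C$, and use the potentials, mutations and complete Jacobian algebras of \cite{DWZ}. A potential is \textbf{nondegenerate} if no sequence of mutations creates a $2$-cycle. The pair $(Q,W)$ is \textbf{Jacobi-finite} if its Jacobian algebra is finite dimensional.

\begin{theorem}[{\cite{BDP}, \cite[Section 5]{Ke}}]\label{thm:keller}
If $Q$ has a reddening sequence and $W$ is nondegenerate, then $(Q,W)$ is Jacobi-finite.
\end{theorem}

Deleting a vertex $k$, together with the terms of $W$ that pass through it, replaces the Jacobian algebra $\Lambda$ by $\Lambda/\Lambda e_k\Lambda$. A \textbf{minor} of $(Q,W)$ is a quiver with potential obtained from it by mutations and deletions of vertices. It is \textbf{proper} if it has fewer vertices. Jacobi-finiteness and nondegeneracy pass to minors \cite{DWZ,LF}. For nondegenerate $W$, the quivers of the minors are exactly the induced subquivers of the quivers in $\Mut(Q)$.

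\begin{example}\label{ex:graded}
The following quivers are positively graded. For a once-punctured closed surface the kernel is spanned by $(1,\dots,1)$. For $\mathbb X_7$ it is spanned by the vector with entry $2$ at the central vertex and $1$ elsewhere, and for the other quiver in its class by $(1,\dots,1)$. The kernel for an oriented triangle with multiplicities $a,b,c>0$ is spanned by a permutation of $(a,b,c)$. Hence every quiver with three vertices that is not mutation-acyclic is positively graded.
\end{example}

\section{Rigid objects and their presentations}\label{sec:pres}

Let $\CC$ be a $\mathbb C$-linear, Hom-finite, Krull--Schmidt, $2$-Calabi--Yau triangulated category. Fix a basic cluster-tilting object $T=T_1\oplus\dots\oplus T_n$, and put $\Lambda=\End(T)$ and $FX=\Hom(T,X)$. Modules are finite dimensional right $\Lambda$-modules, and $S_1,\dots,S_n$ are the simple ones. We write $\hom$ and $\ext$ for the dimensions of $\Hom_\Lambda$ and $\Ext^1_\Lambda$.

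Dimension vectors lie in $\R^n$. A \textbf{weight} is a linear function $\theta$ on $\R^n$, and we write $\theta(L)$ for its value on the dimension vector of $L$. We identify the classes $[T_i]$ and $[FT_i]$ with the $i$th coordinate function.

\begin{theorem}[{\cite[Section 3]{Pa}}]\label{thm:palu}
There is a skew-symmetric bilinear form $\beta$ on $\R^n$ such that, for all modules $N$ and $L$,
\[
\beta(N,L)=\ext(N,L)-\hom(N,L)-\ext(L,N)+\hom(L,N).
\]
\end{theorem}

Up to a sign convention, the matrix $(\beta(S_i,S_j))$ is the exchange matrix of $T$.

A \textbf{presentation} is a map $f\colon P_1\to P_0$ of projective modules, and its weight is $\delta(f)=[P_0]-[P_1]$. Let $\nu$ be the Nakayama functor and $D$ the vector space dual. Put
\[
C_f=\coker f,\qquad \tau_f=\ker\nu f,\qquad E(f,L)=\coker\Hom(f,L).
\]
From $\Hom(L,\nu P)=D\Hom(P,L)$ we get $\Hom(L,\tau_f)=DE(f,L)$, and so
\begin{equation}\label{eq:weight}
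\delta(f)(L)=\hom(C_f,L)-\hom(L,\tau_f).
\end{equation}
The space $\Ext^1(C_f,L)$ embeds in $E(f,L)$, and dually $\Ext^1(L,\tau_f)$ embeds in $D\Hom(C_f,L)$. Therefore
\begin{equation}\label{eq:euler}
\hom(C_f,L)-\ext(C_f,L)\geq\delta(f)(L),\qquad
\hom(L,\tau_f)-\ext(L,\tau_f)\geq-\delta(f)(L).
\end{equation}

Every object $X$ lies in a minimal triangle $T^1\to T^0\to X\to T^1[1]$ with $T^0,T^1\in\add T$. Applying $F$ gives a presentation $f_X$ with cokernel $FX$. Its weight $\delta(X)$ is the \textbf{index} of $X$. In particular $\delta(T_i[1])=-[T_i]$ and $F(T[1])=0$.

An object $X$ is \textbf{rigid} if $\Hom(X,X[1])=0$, and two rigid objects are \textbf{compatible} if their sum is rigid. We use the following standard facts \cite{AIR,DK,DF}. The object $X$ is rigid if and only if $f=f_X$ satisfies $\Hom(C_f,\tau_f)=0$, and up to contractible summands every presentation with this property comes from a rigid object. If $X$ is rigid, then $T^0$ and $T^1$ have no common summand, and $f_X$ has a dense orbit in $\Hom(FT^1,FT^0)$. Hence a rigid object is determined by its index.

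For a weight $\theta$, define the following classes of modules:
\begin{align*}
\Tb_\theta&=\{M:\theta(N)\geq0\text{ for all quotients $N$ of $M$}\},\\
\TT_\theta&=\{M:\theta(N)>0\text{ for all nonzero quotients $N$ of $M$}\},\\
\Fb_\theta&=\{M:\theta(L)\leq0\text{ for all submodules $L$ of $M$}\}.
\end{align*}
Then $(\TT_\theta,\Fb_\theta)$ is a torsion pair \cite{BKT}.

Suppose that $\theta$ is rational. We say that a property holds for a \textbf{general presentation in direction $\theta$} if, for all sufficiently divisible $m>0$, it holds on a dense open subset of $\Hom(P_1,P_0)$, where $[P_0]-[P_1]=m\theta$ and $P_0,P_1$ have no common summand. Finitely many such properties can be imposed at once. If $\theta$ is a positive multiple of the index of a rigid object $R$, then a general presentation in direction $\theta$ is a direct sum of copies of $f_R$.

\begin{theorem}[{\cite[Theorem 3.6]{Fei}; see also \cite{AI}}]\label{thm:fei}
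Let $\theta$ be rational, and let $N\in\Fb_\theta$ and $K\in\Tb_\theta$. A general presentation $f$ in direction $\theta$ satisfies $\Hom(C_f,N)=0$ and $\Hom(K,\tau_f)=0$.
\end{theorem}

Conversely, \eqref{eq:weight} shows that $\Hom(K,\tau_f)=0$ implies $K\in\Tb_{\delta(f)}$.

\section{Equilibria and the Rigidity Theorem}\label{sec:eq}

\subsection{Equilibria}
For an object $X$, let $\NN(X)\subset\R^n$ be the convex hull of the dimension vectors of the quotients of $FX$. Then $\NN(X\oplus Y)$ is the Minkowski sum $\NN(X)+\NN(Y)$.

\begin{definition}
A \textbf{mixture} is a finite formal sum $h=\sum a_jX_j$ of indecomposable objects with real coefficients $a_j\geq0$. We identify objects with the mixtures that have integer coefficients, and put
\[
\delta(h)=\sum a_j\delta(X_j),\qquad \NN(h)=\sum a_j\NN(X_j).
\]
A mixture is \textbf{rational} if its coefficients are. It is \textbf{rigid} if the direct sum of the $X_j$ with $a_j>0$ is rigid. It is \textbf{full} if every $T_i[1]$ has positive coefficient.
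\end{definition}

\begin{definition}
The \textbf{weight of $h$ at} $d\in\NN(h)$ is
\[
\theta_d=\delta(h)+\beta(d,-).
\]
We call $d$, or the pair $(h,d)$, an \textbf{equilibrium} if the minimum of $\theta_d$ on $\NN(h)$ is attained at $d$. It is rational if $h$ and $d$ are. Two equilibria $(h,d)$ and $(h',d')$, with weights $\theta$ and $\theta'$, are \textbf{linked} if $d'$ minimizes $\theta$ on $\NN(h')$ and $d$ minimizes $\theta'$ on $\NN(h)$.
\end{definition}

These notions are unchanged when $(h,d)$ is multiplied by a positive number. We write $\PP(h)=\{\theta_d:d\in\NN(h)\}$, so that $\PP(h)=\sum a_j\PP(X_j)$. Note that $h$ has an equilibrium of weight zero if and only if $0\in\PP(h)$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item The equilibria of $h$ form a nonempty convex polytope, which is rational if $h$ is. Any two of them are linked.
\item If $(h,d)$ and $(h',d')$ are linked, with weights $\theta$ and $\theta'$, then $(h+h',d+d')$ is an equilibrium with weight $\theta+\theta'$.
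\item The only equilibrium of a rigid object $X$ is $d=0$. If $X\neq0$, then $0\notin\PP(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $G(d,d')=\theta_d(d'-d)=\delta(h)(d'-d)+\beta(d,d')$. This function is affine in each variable, and $G(d,d')=-G(d',d)$. The minimax theorem gives $\max_d\min_{d'}G(d,d')=0$, so equilibria exist. They are cut out of $\NN(h)$ by the inequalities $G(d,d')\geq0$, where $d'$ runs over the vertices. If $d$ and $d'$ are both equilibria, then $G(d,d')=G(d',d)=0$, so they are linked.

(2) Each of $\theta$ and $\theta'$ is minimized on $\NN(h)$ at $d$ and on $\NN(h')$ at $d'$.

(3) A nonzero quotient $N$ of $FX$ has $\Hom(N,\tau_{f_X})=0$, so $\delta(X)(N)>0$ by \eqref{eq:weight}. An equilibrium $d$ satisfies $\delta(X)(d)=\theta_d(d)\leq\theta_d(0)=0$. Hence $d=0$. Its weight is $\delta(X)$, which is nonzero if $X$ is.
\end{proof}

\begin{lemma}[Path Lemma]\label{lem:path}
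Let $h_0$ and $h_1$ be rational mixtures and put $h_s=(1-s)h_0+sh_1$. The set
\[
\Gamma=\{(s,d):0\leq s\leq1,\ d\text{ is an equilibrium of }h_s\}
\]
is connected. It is a finite union of rational polytopes, in each of which any two equilibria are linked. Consequently, any two rational points of $\Gamma$ are joined by a finite sequence of rational points of $\Gamma$ in which consecutive terms are linked.
\end{lemma}

\begin{proof}
The set $\Gamma$ is compact, and its fibres over $[0,1]$ are nonempty and convex. So it is connected.

Let $\sigma$ be a closed cone in the common refinement of the inner normal fans of $\NN(h_0)$ and $\NN(h_1)$. Let $\Phi_0$ and $\Phi_1$ be the faces of these polytopes on which all weights in $\sigma$ are minimal. Put
\[
\Gamma_\sigma=\{(s,d):0\leq s\leq 1,\ d\in(1-s)\Phi_0+s\Phi_1,\ \delta(h_s)+\beta(d,-)\in\sigma\}.
\]
This is a rational polytope, since the first two conditions describe the convex hull of $\{0\}\times\Phi_0$ and $\{1\}\times\Phi_1$. Its points are equilibria, and any two are linked. Each point of $\Gamma$ lies in $\Gamma_\sigma$ for the cone $\sigma$ that contains its weight in its relative interior. The last assertion follows because two rational polytopes that meet have a rational point in common.
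\end{proof}

\subsection{Rigidity}
The following inequality holds over any finite dimensional algebra.

\begin{lemma}\label{lem:ineq}
Let $f$ and $g$ be presentations, let $N$ be a quotient of $C_g$, and let $L$ be a submodule of $\tau_f$. Then
\[
\hom(C_g,\tau_f)\geq\delta(g)(L)-\delta(f)(N)+\ext(N,L)-\hom(N,L).
\]
\end{lemma}

\begin{proof}
Apply $\Hom(C_g,-)$ and $\Hom(N,-)$ to $0\to L\to\tau_f\to\tau_f/L\to0$. The two long exact sequences give
\begin{align*}
\hom(C_g,\tau_f)&\geq\hom(C_g,L)-\ext(C_g,L)+\hom(C_g,\tau_f/L),\\
\hom(N,\tau_f/L)&\geq\hom(N,\tau_f)-\ext(N,\tau_f)+\ext(N,L)-\hom(N,L).
\end{align*}
Since $N$ is a quotient of $C_g$, we have $\hom(C_g,\tau_f/L)\geq\hom(N,\tau_f/L)$. Now use \eqref{eq:euler}.
\end{proof}

\begin{lemma}\label{lem:key}
Let $X$ be an object. Write $d\in\NN(X)$ as a convex combination, with positive coefficients, of the dimension vectors of quotients $N_1,\dots,N_m$ of $FX$. Let $\theta$ be a rational weight that is minimized on $\NN(X)$ at $d$. Then all $N_i$ lie in $\Fb_\theta$, and a general presentation $f$ in direction $\theta$ has the following properties.
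\begin{enumerate}
\item $\Hom(C_f,N_i)=0$ for all $i$.
\item If $L\subseteq\tau_f$ and $\Hom(L,N_i)=0$ for all $i$, then $\delta(X)(L)+\beta(d,L)\leq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $N_i$ minimizes $\theta$ among the quotients of $FX$. Hence $N_i\in\Fb_\theta$, and the kernel $K_i$ of $FX\to N_i$ lies in $\Tb_\theta$. Theorem \ref{thm:fei} gives (1) and also $\Hom(K_i,\tau_f)=0$. By \eqref{eq:weight},
\[
\hom(FX,\tau_f)=\hom(N_i,\tau_f)=-\delta(f)(N_i).
\]
Let $L$ be as in (2). Lemma \ref{lem:ineq} with $g=f_X$ gives
\[
0\geq\delta(X)(L)+\ext(N_i,L)-\hom(N_i,L)\geq\delta(X)(L)+\beta(N_i,L),
\]
where the second inequality follows from Theorem \ref{thm:palu} and $\Hom(L,N_i)=0$. Averaging over $i$ proves (2).
\end{proof}

\begin{definition}
If the weight of a rational equilibrium $(h,d)$ equals $\delta(R)$ for a rigid rational mixture $R$, we call $R$ the \textbf{centre} of $(h,d)$, and a centre of $h$.
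\end{definition}

An equilibrium has at most one centre, since rigid objects are determined by their indices.

\begin{theorem}[Rigidity Theorem]\label{thm:rigid}
\begin{enumerate}
\item Every rational equilibrium of a full mixture has a centre.
\item If two linked rational equilibria have centres $R$ and $R'$, then $R+R'$ is rigid.
\end{enumerate}
\end{theorem}

\begin{proof}
After rescaling we may assume that the mixtures are objects. We first prove the following.
\begin{itemize}
\item[($*$)] Let $(X,d)$ be a rational equilibrium with weight $\eta$, and let $\theta$ be a rational weight minimized on $\NN(X)$ at $d$. Then $\tau_f\in\Fb_\eta$ for a general presentation $f$ in direction $\theta$.
\end{itemize}
Choose quotients $N_i$ as in Lemma \ref{lem:key}. They lie in $\Fb_\eta$, because $\eta$ is also minimized at $d$. Let $L$ be the largest submodule of $\tau_f$ in $\TT_\eta$. Then $\Hom(L,N_i)=0$ for all $i$, so Lemma \ref{lem:key}(2) gives $\eta(L)\leq0$. Hence $L=0$, which proves ($*$).

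(1) Let $(X,d)$ be a rational equilibrium with weight $\theta$, where $X=X_0\oplus T[1]$. Note that $FX_0=FX$ and $\NN(X_0)=\NN(X)$. By ($*$) there is a presentation $f_1$, of weight a positive multiple of $\theta$, with $\tau_{f_1}\in\Fb_\theta$. Let $f$ be a general presentation in direction $\theta$. By Theorem \ref{thm:fei} we have $\Hom(C_f,\tau_{f_1})=0$, and so $C_f\in\Tb_\theta$. We may also assume that $f$ satisfies Lemma \ref{lem:key} for $X_0$, $d$ and $\theta$.

Let $L$ be the image of a map $C_f\to\tau_f$. As a quotient of $C_f$, it satisfies $\theta(L)\geq0$ and $\Hom(L,N_i)=0$ for all $i$. Since it is also a submodule of $\tau_f$, Lemma \ref{lem:key}(2) gives
\[
0\leq\theta(L)=\delta(X_0)(L)+\beta(d,L)-\dim L\leq-\dim L.
\]
Thus $L=0$. So $\Hom(C_f,\tau_f)=0$, and a positive multiple of $\theta$ is the index of a rigid object.

(2) Apply ($*$) to the second equilibrium, with $\theta=\delta(R)$. This gives $\tau_f\in\Fb_{\delta(R')}$ for a general $f$ in direction $\delta(R)$. By Theorem \ref{thm:fei}, $\Hom(C_{f'},\tau_f)=0$ for a general $f'$ in direction $\delta(R')$. These are the presentations of positive multiples of $R$ and $R'$. The same holds with the roles exchanged, so $R+R'$ is rigid.
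\end{proof}

\begin{example}
Fullness cannot be dropped. Let $\Lambda$ be the Kronecker algebra, with $\ext(S_1,S_2)=2$, and let $X$ have index $(1,-1)$ and $FX$ indecomposable of dimension vector $(1,1)$. Then $\NN(X)$ is the triangle $0\leq d_2\leq d_1\leq1$, and $\theta_d=(1-2d_2,\,2d_1-1)$. The equilibria are the points $(t,t)$ with $t\leq\frac12$, and those with $t<\frac12$ have no centre. For $0<\varepsilon<1$, the full mixture $X+\varepsilon T[1]$ has the single equilibrium $(\frac{1+\varepsilon}2,\frac{1-\varepsilon}2)$, which has weight zero.
\end{example}

\section{Connectivity of the complex of rigid objects}\label{sec:conn}

As the example shows, a centre can be zero. To obtain paths in $\Delta(\CC)$ we must keep the centres away from zero. We say that $v\in\R^n$ is \textbf{positive on} a mixture $h$ if $\theta(v)>0$ for all $\theta\in\PP(h)$.

\begin{definition}
A \textbf{chain} is a finite sequence of rational equilibria, each with a nonzero centre, such that consecutive terms are linked and the sum of their mixtures is full.
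\end{definition}

By Theorem \ref{thm:rigid}(2), all centres in a chain lie in one component of $\Delta(\CC)$.

\begin{lemma}\label{lem:chain}
Let $X$ and $Y$ be nonzero rigid objects.
\begin{enumerate}
\item Let $h$ be a full rational mixture, and suppose that some $v$ is positive on both $X$ and $h$. Then $(X,0)$ is joined to every rational equilibrium of $h$ by a chain whose mixtures are combinations of $X$ and $h$.
\item If $0$ is not in the convex hull of $\PP(X)\cup\PP(Y)$, then $(X,0)$ is joined to $(Y,0)$ by a chain whose mixtures are combinations of $X$, $Y$ and $T[1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the Path Lemma to $h_s=(1-s)X+sh$. By Lemma \ref{lem:basic}(3) there is only one equilibrium with $s=0$, and its centre is $X$. We may therefore assume that all later terms of the sequence have $s>0$. Their mixtures are full, so they have centres by Theorem \ref{thm:rigid}(1). These centres are nonzero because $v$ is positive on every $h_s$.

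(2) By the separation theorem some $v$ is positive on both $X$ and $Y$. It is also positive on $h=X+Y+\varepsilon T[1]$ for a small rational $\varepsilon>0$. Use (1) to join $(X,0)$ and $(Y,0)$ to the same rational equilibrium of $h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conn}]
Fix a nonzero $v\in\ker\beta$ and put $\deg X=\delta(X)(v)$. Then $\theta(v)=\deg X$ for all $\theta\in\PP(X)$.

Let $X$ and $Y$ be nonzero rigid objects with $\deg X\geq0$ and $\deg Y>0$. A point of the convex hull of $\PP(X)\cup\PP(Y)$ either is positive at $v$ or lies in $\PP(X)$. By Lemma \ref{lem:basic}(3) it is nonzero in both cases. So $X$ and $Y$ lie in the same component of $\Delta(\CC)$, by Lemma \ref{lem:chain}(2).

Choose $i$ with $v_i\neq0$. Then $T_i$ and $T_i[1]$ have nonzero degrees of opposite signs. Hence all nonzero rigid objects of degree at least zero lie in one component. Replacing $v$ by $-v$, so do all nonzero rigid objects of degree at most zero. It follows that $\Delta(\CC)$ is connected if some nonzero rigid object has degree zero. If $r\geq2$, we can choose $v$ with $v_1=0$, and then $T_1$ is such an object.

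Finally, suppose that $r=1$ and that no nonzero rigid object has degree zero. We may take $v$ integral. Two compatible objects then have degrees of the same sign, since otherwise a sum of copies of them would have degree zero. So there are exactly two components. The shift is an automorphism of $\Delta(\CC)$ that takes $T_i$ to $T_i[1]$, so it exchanges them.
\end{proof}

\section{Mutation and restriction of centres}\label{sec:mut}

From now on $(Q,W)$ is Jacobi-finite and nondegenerate, and $\CC$ is its cluster category \cite{Am}. A cluster-tilting object is \textbf{reachable} if it is obtained by mutations from the canonical one. A rigid mixture is reachable if its terms are summands of one reachable cluster-tilting object. The endomorphism algebra of a reachable cluster-tilting object is the Jacobian algebra of the corresponding mutation of $(Q,W)$ \cite{KY}.

The indices of reachable rigid objects are the $g$-vectors of cluster monomials \cite{Pl1}. By \cite[Proposition 2.10]{BDP} and the duality between $c$-vectors and $g$-vectors \cite{NZ}, a sequence is reddening exactly when its final $g$-vectors are the negatives of the initial ones. So, for any reachable $T$,
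\begin{equation}\label{eq:red}
\text{$Q$ has a reddening sequence if and only if $T[1]$ is reachable.}
\end{equation}

In this section all mixtures are rational and have rigid indecomposable terms. The terms need not be compatible.

\subsection{Mutation}

\begin{lemma}\label{lem:mut}
The centres of a mixture are the same for all reachable choices of $T$.
\end{lemma}

\begin{proof}
Let $T=\overline T\oplus T_k$, and let $T'=\overline T\oplus T_k^*$ be its mutation, with exchange triangles
\[
T_k^*\to U_+\to T_k\to T_k^*[1],\qquad T_k\to U_-\to T_k^*\to T_k[1].
\]
Primes will refer to $T'$. Write $d=(\bar d,d_k)$, and write $\theta_k=\theta(S_k)$ for a weight $\theta$. We have
\[
\beta(S_k,-)=[U_+]-[U_-]=-\beta'(S_k',-).
\]
Define $\psi_\pm(d)=(\bar d,\,[U_\pm](\bar d)-d_k)$ and $\varphi_\pm(\theta)=\theta\circ\psi_\pm^{-1}$. The rule of matrix mutation says that $\beta'(\psi_\pm d,\psi_\pm e)=\beta(d,e)$. By \cite{DK}, a rigid object $Z$ satisfies
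\begin{equation}\label{eq:index}
\delta'(Z)=\varphi_\pm(\delta(Z))\qquad\text{if }\pm\delta(Z)_k\geq0.
\end{equation}

We may assume that the mixture is an object $X=\sum a_jX_j$. Put $c_\pm=\sum a_j\max(0,\mp\delta(X_j)_k)$. Summing \eqref{eq:index} over the terms of $X$ gives
\[
\delta'(X)=\varphi_\pm(\delta(X))-c_\pm\,\beta'(S_k',-).
\]
Hence the affine maps $A_\pm(d)=\psi_\pm(d)+(0,c_\pm)$ satisfy
\begin{equation}\label{eq:A}
\theta'_{A_\pm d}=\varphi_\pm(\theta_d),\qquad A_-d-A_+d=(0,(\theta_d)_k).
\end{equation}

Next we compare $\NN(X)$ with $\NN'(X)$. Fix an $\End(\overline T)$-submodule $K$ of $\Hom(\overline T,X)$, viewed as a functor on $\add\overline T$. Let $K_{\min}\subseteq K_{\max}\subseteq\Hom(T_k,X)$ be the image of $K(U_-)$ and the preimage of $K(U_+)$. Since there is no loop at $k$, the submodules of $FX$ that restrict to $K$ correspond to the subspaces between $K_{\min}$ and $K_{\max}$. In the same way, the submodules of $F'X$ that restrict to $K$ correspond to the subspaces of $\Hom(T_k^*,X)$ between the image $K'_{\min}$ of $K(U_+)$ and the preimage $K'_{\max}$ of $K(U_-)$. The second exchange triangle gives an exact sequence
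\[
0\to\frac{\Hom(T_k^*,X)}{K'_{\max}}\to\frac{\Hom(U_-,X)}{K(U_-)}\to\frac{\Hom(T_k,X)}{K_{\min}}\to H\to0,
\]
where $H$ is the cokernel of $\Hom(U_-,X)\to\Hom(T_k,X)$. The dimension of $H$ is the multiplicity of $S_k$ in the top of $FX$, which is $c_-$. The first triangle gives a similar sequence, with $U_+$ and $c_+$.

Thus $\NN(X)$ and $\NN'(X)$ have the same projection along the $k$th coordinate. Taking convex hulls, we see that $A_-$ maps the upper boundary of $\NN(X)$, with respect to this coordinate, onto the lower boundary of $\NN'(X)$. Likewise $A_+$ maps the lower boundary of $\NN(X)$ onto the upper boundary of $\NN'(X)$.

Now let $d$ be a rational equilibrium with centre $R$ and weight $\theta$. Suppose that $\theta_k\geq0$; the other case is symmetric. If $\theta_k>0$, then $d$ lies on the lower boundary, so $A_+d\in\NN'(X)$. If $\theta_k=0$, then $A_+$ and $A_-$ agree on the fibre through $d$ by \eqref{eq:A}, and map it onto the corresponding fibre of $\NN'(X)$. So again $A_+d\in\NN'(X)$.

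The weight $\varphi_+(\theta)$ has $k$th coordinate $-\theta_k\leq0$. Its minimum on $\NN'(X)$ is therefore attained on the upper boundary, which lies in $A_+(\NN(X))$. Since $\varphi_+(\theta)\circ A_+$ differs from $\theta$ by a constant, the minimum is attained at $A_+d$. By \eqref{eq:A} and \eqref{eq:index}, $A_+d$ is an equilibrium for $T'$ with weight $\varphi_+(\theta)=\delta'(R)$.
\end{proof}

\subsection{Restriction}
Let $T$ be reachable and fix a vertex $k$. The algebra $\Lambda^\circ=\Lambda/\Lambda e_k\Lambda$ is the Jacobian algebra of a proper minor of $(Q,W)$. Let $\CC^\circ$ be the cluster category of this minor and $T^\circ$ its canonical cluster-tilting object.

Let $X$ be rigid. The cokernel $M$ of $f_X\otimes_\Lambda\Lambda^\circ$ is the largest quotient of $FX$ that vanishes at $k$. Since $E(f_X,-)$ is right exact, $E(f_X,M)=0$. So $f_X\otimes_\Lambda\Lambda^\circ$ is the presentation of a rigid object $\pi X$ of $\CC^\circ$. Its index is obtained from $\delta(X)$ by dropping the $k$th coordinate. We extend $\pi$ linearly to mixtures.

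On the indecomposable rigid objects that are compatible with $T_k$ and different from it, $\pi$ is the reduction of Iyama--Yoshino and Jasso \cite{IY,Ja}. It maps them bijectively to the indecomposable rigid objects of $\CC^\circ$, and it preserves and reflects compatibility.

\begin{lemma}\label{lem:res}
\begin{enumerate}
\item The map $\pi$ takes cluster-tilting objects to cluster-tilting objects, possibly with repeated summands. It takes those connected by mutations to $T$, or to $T[1]$, to ones connected to $T^\circ$, or to $T^\circ[1]$, respectively.
\item Let $R$ be a rigid mixture in which $T_k$ occurs. If $\pi R$ is reachable, then so is $R$.
\item If $R$ is a centre of $h$ and $T_k$ occurs in $R$, then $\pi R$ is a centre of $\pi h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The indices of the summands of a cluster-tilting object form a basis, so their images span a space of dimension $n-1$. A rigid object of $\CC^\circ$ with $n-1$ distinct summands is cluster-tilting. For the same reason, if two cluster-tilting objects share $n-1$ summands, then their images share at least $n-2$, and so are equal or related by a mutation. Finally $\pi T=T^\circ$ and $\pi(T[1])=T^\circ[1]$.

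(2) By the bijection above, every sequence of mutations of $T^\circ$ lifts to a sequence of mutations of $T$ that fixes $T_k$.

(3) Let $d$ be an equilibrium with centre $R$. After rescaling, choose quotients $N_i$ as in Lemma \ref{lem:key}. For a general presentation $f$ in direction $\delta(R)$, the projective module $FT_k$ is a summand of $C_f$. So Lemma \ref{lem:key}(1) gives $d_k=0$. The polytope $\NN(\pi h)$ is the face $d_k=0$ of $\NN(h)$, and the form of $\Lambda^\circ$ is the restriction of $\beta$. Hence $d$ is an equilibrium of $\pi h$, with weight $\delta(\pi R)$.
\end{proof}

\section{Existence of reddening sequences}\label{sec:red}

A path in $\Delta(\CC)$ need not come from a sequence of mutations. We now show by induction that the paths given by chains do. Call a rational mixture \textbf{admissible} if each of its terms is reachable or is the shift of a reachable object.

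\begin{proposition}\label{prop:ind}
Suppose that every proper minor of $(Q,W)$ has a reddening sequence.
\begin{enumerate}
\item Fix a reachable $T$. Let $(h,d)$ and $(h',d')$ be linked rational equilibria of admissible mixtures, with centres $R$ and $R'$, and suppose that $h+h'$ is full. If $R$ is nonzero and reachable, then $R'$ is reachable.
\item Suppose that $Q$ has a reddening sequence. Let $h$ be an admissible mixture in which all summands of some reachable cluster-tilting object occur. Then every centre of $h$ is reachable.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the number of vertices. There is nothing to prove for the empty quiver.

(1) By Lemma \ref{lem:basic}(2) and Theorem \ref{thm:rigid}(2), $R+R'$ is a centre of $h+h'$. Choose a reachable cluster-tilting object $T'$ with a summand $T'_k$ that occurs in $R$. By Lemma \ref{lem:mut}, $R+R'$ is also a centre of $h+h'$ with respect to $T'$. Let $\pi$ be the restriction defined by $T'$ and $k$. By Lemma \ref{lem:res}(3), $\pi(R+R')$ is a centre of $\pi(h+h')$.

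The minor has a reddening sequence. By \eqref{eq:red} and Lemma \ref{lem:res}(1), all terms of $\pi(h+h')$ are reachable, and they include the summands of the reachable cluster-tilting object $\pi(T[1])$. Statement (2) for the minor shows that $\pi(R+R')$ is reachable. By Lemma \ref{lem:res}(2), so is $R+R'$.

(2) By \eqref{eq:red} the reachable objects are closed under $[1]$ and $[-1]$. Using Lemma \ref{lem:mut}, we choose the reachable object $T$ so that $h$ is full. We may assume that some equilibrium of $h$ has nonzero weight. Since the weight is an affine function of the equilibrium, some vertex $d$ of the polytope of equilibria has weight $\theta\neq0$. By (1) and Lemma \ref{lem:basic}(1), it is enough to show that the centre of $(h,d)$ is reachable.

We first perturb $h$ so that no equilibrium has weight zero. Let $\xi$ be a rational weight whose minimum on the polytope of equilibria is attained only at $d$. For small $\varepsilon>0$, change the coefficients of the $T_i[1]$ to obtain a full mixture $h_\varepsilon$ with
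\[
\delta(h_\varepsilon)=\delta(h)+\varepsilon\xi,\qquad\NN(h_\varepsilon)=\NN(h).
\]
Let $d_\varepsilon$ be any equilibrium of $h_\varepsilon$. Its weight is $\eta=\theta+\varepsilon\xi+\beta(d_\varepsilon-d,-)$. We have $\eta(d_\varepsilon-d)\leq0\leq\theta(d_\varepsilon-d)$, and therefore $\xi(d_\varepsilon)\leq\xi(d)$. Every limit point of such $d_\varepsilon$ as $\varepsilon\to0$ is an equilibrium of $h$, so it equals $d$.

It follows that, for small $\varepsilon$, all equilibria of $h_\varepsilon$ have weight close to $\theta$. In particular $0\notin\PP(h_\varepsilon)$. Apply the Path Lemma to a short segment of the mixtures $h_\varepsilon$ starting at $h$. One of its finitely many polytopes contains points with arbitrarily small $\varepsilon>0$, and so contains $(h,d)$. We can therefore choose a small rational $\varepsilon>0$ and a rational equilibrium $(h_\varepsilon,d_\varepsilon)$ linked to $(h,d)$.

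Since $0\notin\PP(h_\varepsilon)$, some $v$ is positive on $h_\varepsilon=\sum a_jX_j$. The minimum of $v$ on $\PP(h_\varepsilon)$ is the weighted sum of its minima on the $\PP(X_j)$, so $v$ is positive on some term $X_j$. Lemma \ref{lem:chain}(1) gives a chain of admissible mixtures from $(X_j,0)$ to $(h_\varepsilon,d_\varepsilon)$, and we append $(h,d)$ to it. The first centre is the reachable object $X_j$. By (1), all centres in the chain are reachable.
\end{proof}

\begin{proposition}\label{prop:min}
Suppose that every proper minor of $(Q,W)$ has a reddening sequence and that $Q$ does not. Then $Q$ is positively graded.
\end{proposition}

\begin{proof}
The quiver $Q$ has at least two vertices. Let $T$ be any reachable cluster-tilting object. We must show that the kernel of its form $\beta$ is spanned by a strictly positive vector.

First, no $T_j[1]$ is reachable. Otherwise $T_j[1]$ is a summand $T'_k$ of a reachable $T'$. For the corresponding restriction $\pi$, the object $\pi(T[1])$ is reachable by Lemma \ref{lem:res}(1), because the minor has a reddening sequence. Then $T[1]$ is reachable by Lemma \ref{lem:res}(2), contrary to \eqref{eq:red}.

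By Lemma \ref{lem:chain}(2) and Proposition \ref{prop:ind}(1), it follows that $0$ lies in the convex hull of $\PP(T_i)\cup\PP(T_j[1])$ for all $i$ and $j$. Here $\PP(T_j[1])$ is the single point $-[T_j]$, and $0\notin\PP(T_i)$. So there are $d^{ij}\in\NN(T_i)$ and $c_{ij}>0$ such that
\begin{equation}\label{eq:ray}
[T_i]+\beta(d^{ij},-)=c_{ij}\,[T_j].
\end{equation}

Suppose that $\beta$ is nondegenerate. Define $v^j\in\R^n$ by $\beta(-,v^j)=[T_j]$. The numbers $v^j_i=\beta(v^j,v^i)$ form an invertible skew-symmetric matrix. Evaluating \eqref{eq:ray} at $v^j$ gives
\[
v^j_i+d^{ij}_j=c_{ij}\,v^j_j=0.
\]
Since $d^{ij}$ has nonnegative entries, $v^j_i\leq0$ for all $i$ and $j$. A skew-symmetric matrix with this property is zero, which is a contradiction.

So there is a nonzero $v\in\ker\beta$. Evaluating \eqref{eq:ray} at $v$ gives $v_i=c_{ij}v_j$ for all $i$ and $j$. Thus the entries of every nonzero vector in the kernel are nonzero and have the same sign. In particular the kernel is one dimensional.
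\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that (A) holds and that $Q$ has no reddening sequence. Among the minors of $(Q,W)$ without a reddening sequence, choose one with the fewest vertices. It is Jacobi-finite and nondegenerate, so its quiver is positively graded by Proposition \ref{prop:min}. Hence (B) fails.

Conversely, suppose that $Q$ has a reddening sequence. Then (A) holds by Theorem \ref{thm:keller}. By Theorem \ref{thm:muller}, it remains to show that a Jacobi-finite nondegenerate quiver with potential that is positively graded has no reddening sequence. This is the argument of Ladkani and Seven. Let $v$ be a positive vector in $\ker\beta$, and use the notation of Lemma \ref{lem:mut}. The vector $v'=\psi_+v=\psi_-v$ lies in $\ker\beta'$. It agrees with $v$ away from $k$, so it is positive. By \eqref{eq:index}, $\delta'(Z)(v')=\delta(Z)(v)$ for every rigid $Z$. By induction, $\delta(Z)(v)>0$ for every nonzero reachable $Z$. Since $\delta(T[1])(v)<0$, the object $T[1]$ is not reachable.
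\end{proof}

\begin{corollary}
Suppose that $Q$ has at most four vertices, or that its exchange matrix has rank at most two. Let $W$ be any nondegenerate potential. Then $Q$ has a reddening sequence if and only if $(Q,W)$ is Jacobi-finite and all induced subquivers with three vertices of the quivers in $\Mut(Q)$ are mutation-acyclic.
\end{corollary}

\begin{proof}
A positively graded quiver has an odd number $m\geq3$ of vertices and an exchange matrix of rank $m-1$. Under either hypothesis, a positively graded minor has $m=3$. Mutation-acyclic quivers have reddening sequences \cite{BDP,Mu}, and the other quivers with three vertices are positively graded by Example \ref{ex:graded}. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Reachability of rigid objects}\label{sec:reach}

\begin{proof}[Proof of Theorem \ref{thm:reach}]
All minors of $(Q,W)$ have reddening sequences. Replace $(Q,W)$ by a minor with the fewest vertices that has an unreachable rigid object. It has at least two vertices. We show that $\Delta(\CC)$ is disconnected and that $\beta$ is nondegenerate.

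Let $T_k$ be a reachable indecomposable object, and let $R$ be a rigid object compatible with it. By minimality $\pi(R\oplus T_k)$ is reachable, so $R$ is reachable by Lemma \ref{lem:res}(2). Hence the reachable rigid objects form a union of components of $\Delta(\CC)$. They form a single component, because adjacent cluster-tilting objects share a summand. Since there is an unreachable rigid object, $\Delta(\CC)$ is disconnected.

By \eqref{eq:red}, the shift preserves the component of reachable objects. If $\beta$ were degenerate, then Theorem \ref{thm:conn} would say that there are two components and that the shift exchanges them. So $\beta$ is nondegenerate.

Finally, suppose that the original exchange matrix has rank at most two. The rank is preserved by mutation and does not increase under restriction. So a nonempty minor with invertible exchange matrix has two vertices and is acyclic. All its rigid objects are reachable by \cite{BMRRT}, and its complex is connected. Hence the original category has no unreachable rigid object.
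\end{proof}

\end{document}
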